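\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Int}{\mathsf{Int}}
\newcommand{\new}{\mathsf{new}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\st}{\mathsf{stamp}}
\newcommand{\df}{\mathsf{def}}
\newcommand{\sem}[1]{\llbracket #1 \rrbracket}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sQ}{\mathsf{Q}}

\title{Access Levels for Pointer Machines:\\
Kolmogorov Machines Cannot Simulate\\ Sch\"onhage Machines in Real Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that Kolmogorov--Uspensky machines cannot simulate Sch\"onhage's storage modification machines in real time, or even on-line in linear time. We give a problem over a finite alphabet which a Sch\"onhage machine solves with constant delay, and on which every on-line Kolmogorov--Uspensky machine needs $\Omega(n \log\log n/\log\log\log n)$ steps. The same bound holds for purely functional programs, strict or lazy. The proof assigns access levels to pointers and derives the bound from a \emph{no-flow theorem}. It makes no assumption about how the machine encodes its data.
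\end{abstract}

\section{Introduction}

A pointer machine computes by rewiring a finite graph, a few edges at a time. There are two classical versions. In the machines of Kolmogorov and Uspensky \cite{KU58}, the graph is undirected and has bounded degree. In the storage modification machines of Sch\"onhage \cite{Sch80}, it is directed and only the out-degree is bounded, so any number of nodes may point to the same node. A Sch\"onhage machine can simulate a Kolmogorov machine in real time. In the other direction, a logarithmic slowdown suffices. Whether the two models are real-time equivalent is a question which goes back to \cite{Sch80}; see also \cite{Gur88,vEB90,BA95}. To our knowledge, no superconstant lower bound on the slowdown has been proved.

A related question arises in functional programming. Pippenger \cite{Pip97} gave a problem which takes time $O(n)$ in Lisp with mutation, and $\Omega(n\log n)$ without it. His theorem has two restrictions. The computation is \emph{on-line}: each answer is due before further input is read. It is also \emph{symbolic}: the inputs are atoms from an infinite supply, which can only be moved and compared. Bird, Jones and de Moor \cite{BJM97} then solved his problem in linear time with a pure \emph{lazy} program. This left open whether the separation holds for ordinary bits, and whether any problem separates lazy evaluation from mutation.

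All three questions concern the power of overwriting a node to which many others point.

\begin{example}\label{ex}
Suppose we keep $K$ \emph{slots}, each leading to a record, together with a very large collection of short lists of slots. There are two operations:
\begin{enumerate}
\item Redirect a slot to another record.
\item Choose a list, and read one bit from the record of each slot on it.
\end{enumerate}
A Sch\"onhage machine lets each list point directly to its slots, so that one write updates every list. If the in-degree is bounded, or if nodes cannot be overwritten repeatedly, the obvious implementation searches a tree for each slot, at a cost of $\log K$.
\end{example}

If records were indivisible tokens, a counting argument would show that some such search is needed. But records consist of bits, which a machine may copy, mix and recode. It may even store a record in the identity of a pointer. We shall arrange the input so that the following principle holds, whatever the machine does:
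\begin{quote}
Every pointer has a level. Apart from a small amount of information, a computation can learn about the record in slot $i$ only by coming into contact with a pointer at level $i$.
\end{quote}
Pointers then play the part of the tokens, and the counting argument can be applied to them. The result is a lower bound of $\Omega(n\log\log n/\log\log\log n)$ on the total time for $n$ operations. It answers Sch\"onhage's question in the negative. It also separates both strict and lazy pure programs from programs with mutation, on-line and over a finite alphabet. For strict programs our gap is smaller than Pippenger's, but the symbolic restriction is gone.

\paragraph{The Use of Levels}
Our formulation in terms of moves, justifiers and levels comes from the game semantics for access control of Abramsky and Jagadeesan \cite{AJ09}. In their games, each non-initial move has a unique justifier, fixed in advance of any play, and may be played only if its level is at most that of its justifier. Their No-Flow Theorem says that the levels of the initial moves alone decide whether information can pass between two games.

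We describe the store of a machine in similar terms. A move is an access path from a given node, and its justifier is the path with the last field removed. The level of the initial move bounds the time of last modification of everything reached from it. There are two differences. We cannot impose a level discipline on an arbitrary machine, so we compute levels for which the discipline holds. Also, information from other levels is small rather than absent, so our No-Flow Theorem is followed by an entropy estimate. No theorem of \cite{AJ09} is assumed.

\paragraph{Other Sources}
The proof uses three further ideas from earlier work.
\begin{itemize}
\item Dividing time into epochs of rapidly decreasing length, and stamping each cell with the epoch of its last modification, is the chronogram method of Fredman and Saks \cite{FS89}.
\item The counting in Section~\ref{marksec} is modelled on Chazelle's lower bound for range reporting on pointer machines \cite{Cha90}.
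\item Information-theoretic bounds for on-line computation go back at least to Paul, Seiferas and Simon \cite{PSS81}. Ben-Amram and Galil \cite{BG92} separated pointers from addresses for incompressible data.
\end{itemize}

Section~2 defines a class of \emph{narrow} machines and states the main theorem. Section~3 describes the hard inputs and the assignment of levels. Section~4 proves the No-Flow Theorem and deduces the lower bound. Section~5 applies it to Kolmogorov machines and to functional programs, and Section~6 lists what remains open.

\section{Pointer Machines}

We use one formalism for all the models. Logarithms are to base 2.

\subsection{The Machines}

A \emph{pointer machine} has a finite deterministic program, finitely many registers and finitely many fields. The \emph{nodes} are the natural numbers. A \emph{store} assigns a node $v.f$ to each node $v$ and field $f$. A node is \emph{blank} if all its fields point to itself. Initially every node is blank, and every register holds $0$. Steps are numbered from $1$, and each is of one of the following kinds, where $X$ and $Y$ are registers:
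\begin{description}
\item[Allocation] $X := \new$ puts the number of the current step in $X$. This is a blank node which has not been used before.
\item[Copy] $X := Y$.
\item[Load] $X := Y.f$. We say that it loads \emph{from} the node in $Y$.
\item[Write] $X.f := Y$. We say that it writes the node in $X$.
\item[Test] Branch according to whether $X = Y$.
\item[Input and output] Read a symbol from a finite alphabet and branch on it, or print a bit.
\end{description}
A node is \emph{accessible} if it can be reached from a register by following pointers. An allocated node which ceases to be accessible never becomes accessible again.

\subsection{Narrow Machines}

\begin{definition}
Let $\rho\geq 1$. The \emph{$\rho$-impact} of a step which writes $v$ is the number of accessible nodes having a path of length at most $\rho$ to $v$, just before that step. Other steps have $\rho$-impact $0$. The $\rho$-impact of a set of steps is the sum of their $\rho$-impacts.

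A machine is \emph{narrow} if there is a constant $\Delta$ such that, on every input and for all $T,\rho\geq 1$, the first $T$ steps have $\rho$-impact at most $T\Delta^{\rho}$.
\end{definition}

\begin{proposition}\label{narrowprop}
A machine is narrow if, for some constant $a$, either of the following holds on all inputs:
\begin{enumerate}
\item At every time, each node is the target of at most $a$ pointers from accessible nodes.
\item Each node is written at most $a$ times.
\end{enumerate}
\end{proposition}
\begin{proof}
1. Each step has $\rho$-impact at most $1+a+\dots+a^{\rho}\leq(a+1)^{\rho}$.

2. Draw an edge from $u$ to $v$ whenever one of the first $T$ steps stores $v$ in a field of $u$. This graph has out-degree at most $a$, and it includes every pointer, other than a loop, which is present during these steps. From a given node, at most $(a+1)^\rho$ nodes are reachable along at most $\rho$ edges, and each of them is written at most $a$ times. So the given node contributes at most $a(a+1)^{\rho}$ to the total. At most $T+1$ nodes are in use, so the total is at most $T(2a(a+1))^{\rho}$.
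\end{proof}

We shall use impacts in the following way.

\begin{lemma}\label{impactlemm}
Consider an interval of steps, and the store at its end. The number of accessible nodes having a path of length at most $\rho$ to a node written during the interval is at most the $\rho$-impact of the interval.
\end{lemma}
\begin{proof}
Let $u$ be such a node. Take a shortest path from $u$ to a node $v$ written during the interval, and a step of the interval which writes $v$. We claim that $u$ is counted in the impact of that step. This is clear if $u=v$. Otherwise, no node before $v$ on the path is written during the interval, so the path is present throughout. In particular $u$ is not blank, so it was allocated before the interval. Since it is accessible at the end, it is accessible throughout.
\end{proof}

\subsection{The Problem}

Fix ten registers and four fields $0,1,\mathsf{d},\mathsf{n}$. A \emph{command} is an allocation, copy, load, write or test over these. There are finitely many commands, and they form the input alphabet of the \emph{interpretation problem} $\Int$: execute the given commands in order, starting from the blank store, and print the result of each test.

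A machine solves $\Int$ \emph{on-line} if it prints the result of each test before it reads the next command. We charge to a command the steps from the one which reads it up to, but not including, the next input step. An unrestricted pointer machine solves $\Int$ with a constant number of steps per command, simply by executing it.

\begin{theorem}\label{mainth}
Let $M$ be a narrow machine which solves $\Int$ on-line. There is $\varepsilon>0$ such that, for every sufficiently large $n$, some input of at most $n$ commands takes $M$ at least
\[ \varepsilon\, n\,\frac{\log\log n}{\log\log\log n} \]
steps.
\end{theorem}

Fix such a machine $M$ for the next two sections. Let $g$ be its number of registers. Let $\Delta\geq 2$ witness its narrowness, and take $\Delta$ to be at least its number of fields. All asymptotic estimates are for $n\to\infty$. They may depend on $M$, but are uniform in everything else.

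\section{The Model}

\subsection{The Inputs}

Choose a prime $K$ between $\frac14(\log n)^{1/4}$ and $\frac12(\log n)^{1/4}$, and identify $\mathbb{Z}_K$ with $\{1,\dots,K\}$. Put
\[ m=\lceil\log K\rceil,\qquad r=\lceil 12\log K\rceil,\qquad \ell=\lceil 5\log\log K\rceil, \]
\[ \lambda_i=(K+1-i)K^3,\qquad \pi_i=2^{\lambda_i+K}\qquad(1\leq i\leq K). \]
Note that $\pi_{i+1}$ divides $\pi_i$.

The commands maintain the following version of Example~\ref{ex}. This describes the store being \emph{interpreted}. We assume nothing about how $M$ represents it.
\begin{description}
\item[Records] A record is a complete binary tree of depth $\ell$, holding $2^{\ell}$ bits at its leaves. A leaf holds $0$ if its field $0$ points to itself, and $1$ otherwise.
\item[Tables] Table $i$ has a vertex for each binary string $x_1\cdots x_h$ of length $h=\lambda_i+r$. Its field $e\in\{0,1\}$ points to the vertex $x_2\cdots x_he$, and its field $\mathsf d$ points to a record. The fields $\mathsf n$ link the vertices cyclically in numerical order.
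\item[Slots] There is a linked list of $K$ slots. Slot $i$ points to the first vertex of table $i$, and also to a variable vertex of that table, its \emph{cursor}.
\item[Directory] This is a binary tree of depth $10m$. For each polynomial $p$ of degree at most $9$ over $\mathbb Z_K$, the leaf addressed by the coefficients of $p$ heads a list of $m$ cells. The $k$-th cell points to slot $p(k)$.
\end{description}
Two registers are reserved for the first slot and the root of the directory. A binary tree can be built with $O(1)$ commands per node, using a linked list as a stack. The edges of a table can be installed in one pass, with a second register moving round the cyclic list at double speed. So the tables, slots and directory can be set up with $O(2^{\lambda_1+r})+K^{O(1)}$ commands.

After the set-up come \emph{rounds} $t=0,\dots,R-1$, where $R$ is a multiple of $\pi_1$. Round $t$ has three parts. All random choices are uniform and independent.
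\begin{enumerate}
\item \emph{Refills.} For $i=1,\dots,K$ in this order, if $\pi_i$ divides $t$, replace all the records of table $i$ by records of random bits.
\item \emph{Advance.} For each slot, choose $r$ random \emph{direction bits}, and move the cursor along the corresponding fields.
\item \emph{Queries.} Make $K$ queries. For each, choose a random polynomial $p$ of degree at most $9$, and random $\gamma_1,\dots,\gamma_m\in\{0,1\}^{\ell}$. Descend the directory to the list for $p$. For $k=1,\dots,m$, pass from the $k$-th cell to the record at the cursor of slot $p(k)$, follow $\gamma_k$ to a leaf, and test the bit held there.
\end{enumerate}
Since $2^{r+\ell}=K^{O(1)}$, the set-up and all the refills together take $O(R)$ commands. An advance takes $O(Kr)$ commands, and a query takes $O(m\ell)$. So the input has length at most $CRK\log K\log\log K$, for an absolute constant $C$. Take $R$ to be the largest multiple of $\pi_1$ for which this is at most $n$. Since $\pi_1\leq n^{1/8}$, we have
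\begin{equation}\label{sizeeq}
RK\log^2K=\Theta\Big(n\,\frac{\log K}{\log\log K}\Big)=\Theta\Big(n\,\frac{\log\log n}{\log\log\log n}\Big).
\end{equation}
If one of these inputs takes $M$ more than $RK\log^2K$ steps, there is nothing to prove for this $n$. We therefore assume:
\begin{quote}
$(*)$\quad On each of these inputs, $M$ takes at most $RK\log^2K$ steps.
\end{quote}
We shall show that the expected number of steps is nevertheless $\Omega(RK\log^2K)$. By $(*)$, every node used by $M$ can be written down with $O(K^4)$ bits.

\subsection{Epochs and Stages}

Put
\[ L=K^2,\qquad \rho=\Big\lfloor\frac{\log K}{4\log\Delta}\Big\rfloor,\qquad \tau=\frac{m\rho}{100}. \]
Thus $\Delta^\rho\leq K^{1/4}$ and $\tau=\Theta(\log^2K)$. A query is \emph{cheap} if $M$ spends at most $\tau$ steps on it.

Round $t$ and its queries are \emph{admissible} if $(t\bmod\pi_K)>K^4$. In that case rounds $t-K^4,\dots,t$ contain no refill. The \emph{history} of an admissible query in round $t$ is the part of the computation which precedes it. We divide the history into consecutive intervals.
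\begin{itemize}
\item For $1\leq i\leq K$, \emph{epoch $i$} begins with the first command of the latest refill of table $i$. These beginnings occur in the order $1,\dots,K$. \emph{Epoch $0$} is everything before epoch $1$.
\item \emph{Stage $\sA$} consists of rounds $t-K^4,\dots,t-1$. Epoch $K$ ends where this stage begins.
\item \emph{Stage $\sB$} is the part of round $t$ before the query.
\end{itemize}
The history is \emph{good} if it satisfies the following conditions:
\begin{description}
\item[(g1)] Stage $\sB$ has at most $K\log^3K$ steps.
\item[(g2)] Stages $\sA$ and $\sB$ together have at most $K^6$ steps, and $\rho$-impact at most $K^6\Delta^{\rho}$.
\item[(g3)] For each $i\geq 1$, epochs $i,\dots,K$ together have $L$-impact at most $\pi_iK^3\Delta^L$.
\end{description}

\begin{lemma}\label{goodlemm}
On each of our inputs, all but $o(RK)$ of the $RK$ queries are admissible and have good histories.
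\end{lemma}
\begin{proof}
Count the set-up as part of round $0$, and let $W=K\log^2K$. By $(*)$ and narrowness, the whole run has at most $RW$ steps, $\rho$-impact at most $RW\Delta^\rho$, and $L$-impact at most $RW\Delta^L$.

The fraction of inadmissible rounds is $(K^4+1)/\pi_K$. By Markov's inequality, (g1) can fail in at most a fraction $1/\log K$ of the rounds. Each round lies in at most $K^4+1$ of the windows $t-K^4,\dots,t$. Hence each bound in (g2) can fail in at most a fraction $(K^4+1)W/K^6$ of the rounds.

For (g3), split the rounds into $R/\pi_i$ periods of $\pi_i$ consecutive rounds. Epochs $i,\dots,K$ lie within the period containing $t$. At most a fraction $W/K^3$ of the periods have $L$-impact greater than $\pi_iK^3\Delta^L$. Summing over $i$ gives $W/K^2$. All these fractions tend to $0$.
\end{proof}

From now until Section~\ref{endsec}, we fix an admissible round and the position of a query within it. We call this \emph{the query}, and write $p,\gamma_1,\dots,\gamma_m$ for its parameters. They are independent of its history.

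\subsection{Moves and Levels}

Let $G$ be the store of $M$ at the end of epoch $K$. For a node $v$, let $\st(v)\in\{0,\dots,K\}$ be the last epoch in which $v$ was written, or $0$ if there is none.

\begin{definition}
A \emph{move} is a pair $(z,w)$, where $z$ is a node and $w$ is a word of at most $L$ fields of $M$.
\begin{itemize}
\item Its \emph{denotation} $\sem{z,w}$ is the node reached by following $w$ from $z$ in $G$.
\item The move $(z,\epsilon)$ is \emph{initial}. The \emph{justifier} of $(z,wf)$ is $(z,w)$.
\item The \emph{level} of $z$, and of every move $(z,w)$, is
\[ \lev(z)=\max\{\st(\sem{z,w'})\mid |w'|\leq L\}. \]
\end{itemize}
\end{definition}

So a move inherits its level from its justifier, and never denotes a node stamped above that level. A node allocated after epoch $K$ is blank in $G$ and has level $0$.

Suppose that the history is good. We annotate Stage $\sB$, and the first $\tau$ steps of the query, so that each register \emph{carries} a move denoting the node it holds. Each write after epoch $K$ also receives two moves, its \emph{operands}, which denote its address and its value.
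\begin{itemize}
\item A write in Stage $\sA$ which stores $y$ in a field of $x$ has operands $(x,\epsilon)$ and $(y,\epsilon)$.
\item At the start of Stage $\sB$, a register holding $z$ carries $(z,\epsilon)$.
\item After $X:=\new$ allocates $z$, the register $X$ carries $(z,\epsilon)$.
\item After $X:=Y$, the register $X$ carries the move which $Y$ carried.
\item The operands of $X.f:=Y$ are the moves carried by $X$ and $Y$.
\item For $X:=Y.f$, suppose that the field being read has been written since the end of epoch $K$. The last such write is the \emph{source} of the load, and $X$ now carries its value operand. Otherwise the load has no source, and $X$ now carries $(z,wf)$, where $Y$ carried $(z,w)$.
\end{itemize}
A load with no source reads a field which still has its value in $G$. Hence, by induction, every move denotes the node it should. Each step increases the maximum length of the words by at most one, and $K\log^3K+\tau\leq L$, so no word becomes too long.

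\begin{definition}
An annotated step of Stage $\sB$ or the query \emph{involves level $i$} if a register which it reads carries a move of level $i$, or if it is a load whose source has an operand of level $i$. An index $i\in\{1,\dots,K\}$ is \emph{light} if at most $30\log^3K$ steps of Stage $\sB$ involve level $i$.
\end{definition}

A step involves at most three levels. By (g1), at most $K/10$ indices fail to be light.

\section{Non-Interference Results}

We shall show that a query must come into contact with level $p(k)$ for many positions $k$, and then that a cheap query cannot do so.

\subsection{The No-Flow Theorem}

Fix $i\in\{1,\dots,K\}$. Write $J_{\sA}$, $J_{\sB}$ and $J_{\sQ}$ for the random choices made in Stage $\sA$, in Stage $\sB$ and in the query. We consider an observer who is given
\[ V_i=(I_i,\;P_i,\;J_{\sA},\;S,\;J_{\sB},\;E_i), \]
where the remaining components are as follows.
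\begin{itemize}
\item $I_i$ consists of all random choices made before epoch $i$.
\item $P_i$ lists every node $z$ which is accessible at the end of epoch $K$ and has $\lev(z)>i$, together with $\sem{z,w}$ for all $|w|\leq L$. If this takes $2^{\lambda_i}$ bits or more, $P_i$ is the empty string instead.
\item $S$ gives the step number, the control state and the register contents at the end of Stage $\sA$. It also lists the writes of Stage $\sA$ in order, with their fields, addresses and values, and it gives the level of every node mentioned. If this takes $K^{11}$ bits or more, $S$ is the empty string instead.
\item $E_i$ lists the loads and tests of Stage $\sB$ which involve level $i$, by their positions in the stage. For a test it gives the result. For a load it gives the position of its source among the writes after epoch $K$, or says that there is none. If the history is not good, or $i$ is not light, $E_i$ is the empty string instead.
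\end{itemize}
Note that $P_i$ is determined before Stage $\sA$, that $S$ is determined before Stage $\sB$, and that $E_i$ is determined before the query. By (g2) and the definition of lightness, $E_i$ has $O(\log^4K)$ bits.

\begin{lemma}\label{sizelemm}
If the history is good, neither $P_i$ nor $S$ exceeds its size limit.
\end{lemma}
\begin{proof}
By (g2), $S$ takes $O(K^6\cdot K^4)$ bits. The list $P_K$ has no entries. For $i<K$, a node of level greater than $i$ has a path in $G$, of length at most $L$, to a node written in epochs $i+1,\dots,K$. By Lemma~\ref{impactlemm} and (g3), at most $\pi_{i+1}K^3\Delta^L$ such nodes are accessible. Each needs $O(\Delta^{L}K^4)$ bits. Since $\pi_{i+1}=2^{\lambda_i-K^3+K}$ and $L=K^2$, the total is at most $2^{\lambda_i-K^3+O(K^2)}$.
\end{proof}

\begin{theorem}[No-Flow]\label{nofth}
There is a function of $V_i$ and $J_{\sQ}$ which gives the correct answers to the query whenever the history is good, $i$ is light, the query is cheap, and no step of the query involves level $i$.
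\end{theorem}
\begin{proof}
Assume that these conditions hold. We show how the observer can replay Stage $\sB$ and the query. The commands are determined by $J_{\sB}$ and $J_{\sQ}$. The observer keeps the control state, the step number, the moves carried by the registers, and the list of writes after epoch $K$ with their operands. Their initial values are given by $S$.

For any move $(z,w)$ which occurs, either $z$ is mentioned in $S$, or $z$ is allocated during the replay and has level $0$. So the observer knows the level of every such move. We claim that the observer also knows its denotation, provided that $\lev(z)\neq i$.
\begin{itemize}
\item If $\lev(z)<i$, none of the nodes $\sem{z,w'}$ was written in epochs $i,\dots,K$. By induction on $|w|$, following $w$ from $z$ gives the same node in $G$ as in the store at the start of epoch $i$. That store is determined by $I_i$.
\item If $\lev(z)>i$, then $z$ was allocated before the end of epoch $K$. It is held in a register after that time, so it was accessible at that time. By Lemma~\ref{sizelemm}, $\sem{z,w}$ is listed in $P_i$.
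\end{itemize}

Allocations, copies, writes, input and output can be replayed without knowing any denotations. So can the loads and tests listed in $E_i$. Any other load or test does not involve level $i$.

For such a test, the observer compares the two denotations. For such a load $X:=Y.f$, the observer knows the node $y$ held in $Y$. Consider the recorded writes to field $f$ whose address operand has a level other than $i$ and denotes $y$. The observer can identify these. If the load has a source, that source has no operand of level $i$, so it is the last of them. If the load has no source, there are none. In either case the observer finds the move which $X$ carries next.

The replay thus produces the bits printed by $M$, and these are correct. When the conditions do not hold, the value of the function may be arbitrary.
\end{proof}

\subsection{Protected Records}

Next we show that the observer knows almost nothing about the record in slot $i$. For a random string $X$ of $s$ bits, define its \emph{deficiency} given $V$ by $\df(X\mid V)=s-H(X\mid V)$, where $H$ is Shannon entropy. We use two standard facts \cite{CT06}.
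\begin{description}
\item[(d1)] If $Y$ takes at most $2^a$ values, then $\df(X\mid V,Y)\leq\df(X\mid V)+a$.
\item[(d2)] Suppose that $X$ is split into $N$ blocks $X_1,\dots,X_N$ of equal length, that $J$ is independent of $(X,V)$, and that $j$ is a uniformly distributed index determined by $J$. Then $\df(X_j\mid V,J)\leq\df(X\mid V)/N$.
\end{description}
The second holds because $H(X_j\mid V,J)=\frac1N\sum_{u}H(X_u\mid V)\geq\frac1N H(X\mid V)$.

\begin{proposition}\label{guessprop}
Condition on any value of $p$. Let $1\leq k\leq m$ and $i=p(k)$. Then any function of $V_i$ and $J_{\sQ}$ gives the $k$-th answer to the query with probability at most $\frac12+o(1)$.
\end{proposition}
\begin{proof}
The conditioning does not change the distribution of the history or of $\gamma_1,\dots,\gamma_m$. Let $F$ be the string of all bits in the records of table $i$ at the time of the query. It was chosen at the start of epoch $i$, so $\df(F\mid I_i)=0$.

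Stage $\sA$ supplies at least $K^4\geq\lambda_i$ direction bits for slot $i$. Let $\alpha$ be the last $\lambda_i$ of them, and let $\beta$ be its $r$ direction bits in Stage $\sB$. During the query, the cursor of slot $i$ is at the vertex $\alpha\beta$. Split $F$ into $2^{\lambda_i}$ blocks according to the first $\lambda_i$ bits of the vertex. Each block consists of $2^r$ records, and each record of $2^\ell$ bits. The $k$-th answer reports the bit $F[\alpha][\beta][\gamma_k]$.

We apply (d1) and (d2) three times. First, $\df(F\mid I_i,P_i)\leq2^{\lambda_i}$. The choices $J_{\sA}$ are independent of everything determined before Stage $\sA$, so
\[ \df(F[\alpha]\mid I_i,P_i,J_{\sA})\leq1. \]
Adding $S$ increases this by at most $K^{11}$. The choices $J_{\sB}$ are independent of everything determined before Stage $\sB$, so
\[ \df(F[\alpha][\beta]\mid I_i,P_i,J_{\sA},S,J_{\sB})\leq(1+K^{11})/2^r\leq1. \]
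Adding $E_i$ increases this by $O(\log^4K)$. The choices $J_{\sQ}$ are independent of the history, so
\[ \df(F[\alpha][\beta][\gamma_k]\mid V_i,J_{\sQ})=O(\log^4K)/2^{\ell}=O(1/\log K). \]
Fano's inequality now gives the result.
\end{proof}

\subsection{Counting Marks}\label{marksec}

Suppose that the history is good. We say that a node $v$ is \emph{marked by $i$} if, for some field $f$, the last write to $v.f$ in Stages $\sA$ and $\sB$ has an operand of level $i$. The marks depend only on the history, and each node has at most $2\Delta$ of them.

Let $D$ be the event that the history is good and the query is cheap. When $D$ holds, a position $k\in\{1,\dots,m\}$ is a \emph{hit} if some step of the query loads from a node marked by $p(k)$.

\begin{lemma}\label{contactlemm}
Suppose that $D$ holds, that $i\geq1$, and that no register carries a move of level $i$ at the start of the query. If some step of the query involves level $i$, then the query loads from a node marked by $i$.
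\end{lemma}
\begin{proof}
Take the first such step. A register can acquire a move of level $i$ only through a step involving level $i$, so no register carries one before this step. The step is therefore a load whose source has an operand of level $i$. The source is not in the query, since it would be an earlier step involving level $i$. So it is the last write to the field concerned in Stages $\sA$ and $\sB$.
\end{proof}

\begin{proposition}\label{manyprop}
For each $k$, the probability that $D$ holds and $k$ is not a hit is at most $\frac35+o(1)$.
\end{proposition}
\begin{proof}
Given a good history, call an index \emph{exceptional} if it is not light, or if it is the level of a move carried by a register at the start of the query. There are at most $K/10+g$ exceptional indices. The value $p(k)$ is uniform and independent of the history. So the probability that the history is good and $p(k)$ is exceptional is at most $\frac1{10}+o(1)$.

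Suppose that $D$ holds, that $i=p(k)$ is not exceptional, and that $k$ is not a hit. By Lemma~\ref{contactlemm}, no step of the query involves level $i$. Hence the function of Theorem~\ref{nofth} gives the $k$-th answer correctly. By Proposition~\ref{guessprop}, this has probability at most $\frac12+o(1)$ for each value of $p$.
\end{proof}

We now show that there can only be few hits. Let $G'$ be the store at the start of the query. For a node $u$ which is accessible at that time, let $\Sigma(u)$ be the set of indices which mark some node reachable from $u$ in $G'$ by a path of length at most $\rho$. Call $p$ \emph{scattered} if, for every such $u$, there are at most nine positions $k$ with $p(k)\in\Sigma(u)$.

\begin{lemma}\label{scatlemm}
Given any good history, $p$ is scattered with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Marked nodes are written in Stage $\sA$ or $\sB$. By Lemma~\ref{impactlemm} and (g2), the set $\Sigma(u)$ is non-empty for at most $K^6\Delta^\rho\leq K^{25/4}$ nodes $u$. At most $2\Delta^\rho$ nodes lie within distance $\rho$ of $u$, so $|\Sigma(u)|\leq4\Delta K^{1/4}$.

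The values of $p$ at any ten distinct positions are independent and uniform. Hence $p$ fails to be scattered with probability at most
\[ K^{25/4}\,m^{10}\,(4\Delta K^{-3/4})^{10}=O(m^{10}K^{-5/4}). \qedhere \]
\end{proof}

\begin{proposition}\label{fewprop}
If $D$ holds and $p$ is scattered, there are at most $m/10$ hits.
\end{proposition}
\begin{proof}
Consider the nodes which were in use before the query and are held in a register at some time during it. There are at most $g+\tau$ of them. We arrange them in a forest, whose roots are the nodes held at the start of the query.

Any other such node $v$ first appears through a load $X:=Y.f$. The field read has not been written during the query, or else $v$ would have been held earlier. The node $y$ in $Y$ was not allocated during the query, since the unwritten fields of such a node point to itself. So $y.f=v$ in $G'$, and we make $y$ the parent of $v$. All nodes of the forest are accessible in $G'$.

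For each hit $k$, choose a node of the forest marked by $p(k)$. Let $C_k$ consist of this node and its $\rho$ nearest ancestors, or all its ancestors if it has fewer. Every $u\in C_k$ has $p(k)\in\Sigma(u)$. Since $p$ is scattered, each node lies in at most nine of the sets $C_k$. At most $9g$ of these sets contain a root, and each of the others has $\rho+1$ elements. So the number of hits is at most
\[ 9g+\frac{9(g+\tau)}{\rho+1}\leq18g+\frac{9m}{100}, \]
which is at most $m/10$ for large $n$.
\end{proof}

\subsection{The Lower Bound}\label{endsec}

\begin{proof}[Proof of Theorem~\ref{mainth}]
For a fixed admissible query, let $Z$ be the number of hits if $D$ holds, and $0$ otherwise. By Proposition~\ref{manyprop},
\[ \mathbb E Z\geq m\big(\Pr[D]-\tfrac35-o(1)\big). \]
By Lemma~\ref{scatlemm} and Proposition~\ref{fewprop}, $\mathbb EZ\leq m/10+o(m)$. Hence $\Pr[D]\leq\frac7{10}+o(1)$.

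Now sum over all admissible queries. The expected number which are cheap and have good histories is at most $(\frac7{10}+o(1))RK$. By Lemma~\ref{goodlemm}, the expected number of queries which are not cheap is therefore at least $RK/4$, for large $n$. So on some input $M$ takes at least $RK\tau/4=\Omega(RK\log^2K)$ steps. The theorem follows from \eqref{sizeeq}.
\end{proof}

\section{Kolmogorov vs.\ Sch\"onhage, Pure vs.\ Impure}

It remains to check that the standard models are narrow. Two conventions are harmless. Commands may be coded as binary blocks of fixed length. A node may carry a label from a finite set, each bit of which is stored in a field pointing either to the node itself or to a private auxiliary node. Both change running times by a constant factor, and both preserve the conditions of Proposition~\ref{narrowprop}.

The store of a Kolmogorov--Uspensky machine \cite{KU58,Gur88} is an undirected graph of bounded degree, with an active vertex. Vertices carry labels from a finite set, and the edges at each vertex are distinguished by such labels. A step inspects the neighbourhood of the active vertex, out to a fixed radius, and replaces it according to a finite table. It may also read or print a symbol.

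One machine simulates another \emph{in real time} \cite{Sch80} if it performs the same inputs and outputs in the same order, with the intervals between them stretched by at most a constant factor.

\begin{corollary}
A storage modification machine solves $\Int$ with constant delay, while every Kolmogorov--Uspensky machine which solves it on-line needs $\Omega(n\log\log n/\log\log\log n)$ steps on inputs of length at most $n$. In particular, Kolmogorov--Uspensky machines cannot simulate storage modification machines in real time.
\end{corollary}
\begin{proof}
A storage modification machine keeps the ten registers as fields of its centre node, and executes each command with a bounded number of instructions. A real-time simulation of it would solve $\Int$ on-line in $O(n)$ steps.

Given a Kolmogorov--Uspensky machine, represent each edge by two opposite pointers, and each absent edge by a loop. One step then becomes a bounded number of pointer machine steps, during which all in-degrees remain bounded. The resulting machine is narrow by Proposition~\ref{narrowprop}(1), so Theorem~\ref{mainth} applies.
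\end{proof}

For functional programs we consider two models. The first is pure Lisp as in \cite{Pip97}, with a finite set of atoms. The second is a pure call-by-need language with higher-order functions and algebraic data types, in which time is the number of transitions of an abstract machine such as Sestoft's \cite{Ses97}. The input is a lazy list, whose cells are read as they are demanded. Neither model has arrays or unit-cost arithmetic on unbounded integers.

\begin{corollary}
Lisp with mutation solves $\Int$ with constant delay. Every pure Lisp program, and every pure call-by-need program, which solves it on-line needs $\Omega(n\log\log n/\log\log\log n)$ steps on inputs of length at most $n$.
\end{corollary}
\begin{proof}
With mutation, each interpreted node is a fixed number of cells, and each command takes constant time. Identity of nodes can be tested by temporarily marking one of them.

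In pure Lisp, a cell is written only when it is constructed. For a fixed call-by-need program, a closure consists of one of finitely many pieces of code and a bounded number of pointers. It is thus a node with boundedly many fields. The stack is a linked list of frames of bounded size, which are not modified once built. A closure is written when it is allocated, when its evaluation begins, and when it is replaced by its value. It need never be written again.

In both models, a transition takes a bounded number of pointer machine steps, and each node is written a bounded number of times. Now apply Proposition~\ref{narrowprop}(2) and Theorem~\ref{mainth}.
\end{proof}

\section{Further Directions}

Theorem~\ref{mainth} separates the models, but it leaves several questions open.
\begin{itemize}
\item The best simulations known to us have slowdown $O(\log n)$. Our bound is smaller because the tables must shrink rapidly from one level to the next, which leaves room for only polylogarithmically many slots. Can levels be assigned to tables of equal size?
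\item We have kept the on-line restriction. Whether Kolmogorov and Sch\"onhage machines accept the same languages in linear time, when the whole input may be read first, is not decided here. The same applies to pure and impure programs.
\item Our levels form a chain, given by time, whereas \cite{AJ09} allows any semilattice. Partially ordered levels might give lower bounds for parallel pointer machines, where different parts of the store are built independently.
\end{itemize}

\end{document}
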